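\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\def\N{\mathbb N}
\def\PP{\mathbb P}
\def\OO{\mathcal O}
\def\UU{\mathcal U}
\def\EE{\mathcal E}
\def\so{\mathsf o}
\def\sts{\mathsf s}
\def\stt{\mathsf t}
\def\su{\mathsf u}
\def\sv{\mathsf v}
\def\sw{\mathsf w}
\def\test{{\rm test}}
\def\eps{\varepsilon}

\begin{document}

\title[Nonlinear syzygies of projectively normal varieties]
{First nonlinear syzygies of projectively normal varieties and the
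Eisenbud--Goto conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Eisenbud--Goto regularity conjecture fails for
projectively normal varieties, over any field. For every $p$ we
construct normal graded domains which satisfy Serre's conditions
$(R_p)$ and $(S_{p+1})$ and the Green--Lazarsfeld property $N_p$, and
whose regularity is not bounded by any polynomial in the degree. The
failure is visible at the step of the resolution where nonlinear
syzygies first appear: one of them has degree doubly exponential in a
power of the number of variables.
\end{abstract}

\maketitle

\section{Introduction}\label{section_intro}

Let $K$ be a field, $R:=K[x_1,\ldots,x_n]$, and let $I\subset R$ be a
homogeneous ideal with minimal graded free resolution
$$
\cdots\longrightarrow\bigoplus_jR(-j)^{\beta_{1,j}}\longrightarrow
\bigoplus_jR(-j)^{\beta_{0,j}}\longrightarrow I\longrightarrow0 .
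$$
The {\it Betti diagram} of $I$ has the entry $\beta_{i,i+j}$ in column
$i$ and row $j$, and the label of its last nonzero row is the {\it
regularity} $\reg I$. We say that $I$ has {\it property $N_p$} if
$\beta_{i,j}=0$ whenever $i<p$ and $j\neq i+2$. Thus $I$ is generated by
quadrics and has no nonlinear syzygy before step $p$.

\smallskip
For ideals generated by quadratic monomials, the beginning of the
resolution says a great deal about the rest of it. Fr\"oberg
\cite{Froberg} characterized the edge ideals with linear resolution, and
Eisenbud, Green, Hulek and Popescu \cite{EGHP} found the first nonlinear
step of the others. Fern\'andez-Ramos and Gimenez \cite{FG} proved that
if this step is $p$, then all its nonlinear syzygies have degree $p+3$.
Moreover, property $N_2$ forces the regularity of such an ideal to be
$O(\log n)$ \cite{DHS}. Constantinescu, Kahle and Varbaro asked whether
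the regularity of arbitrary ideals with property $N_2$ can grow linearly
with $n$ \cite[Question~1.1]{CKV}.

\smallskip
Green and Lazarsfeld \cite{GL} introduced property $N_p$ for {\it
projectively normal} varieties, that is, for prime ideals $I$ such that
$R/I$ is normal. Here the expected control on the Betti diagram was the
conjecture of Eisenbud and Goto \cite{EG}: if $K$ is algebraically closed
and $I$ is a prime ideal containing no linear form, then
\begin{equation}\label{eq_EG}
\reg I\leq\deg(R/I)-\codim I+1 .
\end{equation}
McCullough and Peeva \cite{MP} disproved it, but their varieties are not
normal. As far as we know, the projectively normal case has remained
open. We prove the following result.

\begin{theorem}\label{thm_main}
Let $K$ be an arbitrary field and $p\geq1$. There is a constant
$\delta>0$ such that, for infinitely many $n$, the ring
$R=K[x_1,\ldots,x_n]$ contains a homogeneous prime ideal $I$ with the
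following properties\,{\rm:}
\begin{enumerate}
\item\label{item_normal}
$R/I$ is a normal domain satisfying Serre's conditions $(R_p)$ and
$(S_{p+1})$, and it remains so after any extension of $K$.
\item\label{item_linear}
$I$ has property $N_p$.
\item\label{item_jump}
$\beta_{p,j}\neq0$ for some $j\geq2^{2^{n^\delta}}$.
\end{enumerate}
\end{theorem}

A variety cut out by quadrics in $\PP^{n-1}$ has degree at most $2^n$, by
B\'ezout's theorem. Since $\reg I\geq j-p$ in (\ref{item_jump}), we
obtain:

\begin{corollary}\label{cor_EG}
Over any field, the regularity of nondegenerate projectively normal
varieties is not bounded by any polynomial in the degree. In particular,
{\rm(\ref{eq_EG})} fails for projectively normal varieties. For each $p$,
this remains true among those which have property $N_p$, are nonsingular
in codimension $p$, and whose coordinate ring satisfies $(S_{p+1})$.
\end{corollary}

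Inequality (\ref{eq_EG}) holds when $R/I$ is Cohen--Macaulay, and it
holds up to a factor $\dim R/I$ for smooth varieties in characteristic
zero. The corollary shows that no fixed pair of Serre conditions can
replace either hypothesis. Theorem~\ref{thm_main} also shows that the
result of \cite{FG} on the degree of the first nonlinear syzygies has no
analogue for normal varieties, and it answers the question of \cite{CKV}
within this class.

\smallskip
The proof places a syzygy module $E$ of large regularity as a direct
summand in a normal graded domain, and then passes to a Veronese subring.
A Veronese subring of high order would have huge degree and small
regularity, so the order must stay bounded. This requires $E$ to be
generated in low degree. The classical examples of large regularity are
of no use here, since already their first syzygies have large degree. We
therefore begin by constructing modules in which the large degrees are
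postponed to a prescribed step.

\smallskip
In Section~\ref{section_known} we review earlier work and collect the
facts on syzygies that we need. In Section~\ref{section_graphs} we study
a family of graphs each of which is connected or acyclic. In
Section~\ref{section_modules} these graphs are turned into modules
(Proposition~\ref{prop_module}). In Section~\ref{section_normal} we
associate a normal domain to a complex of free modules
(Proposition~\ref{prop_normal}). Section~\ref{section_shape} treats the
Betti diagrams of its Veronese subrings and closes with the proof of
Theorem~\ref{thm_main}.

\section{The Eisenbud--Goto conjecture and related bounds}
\label{section_known}

Inequality (\ref{eq_EG}) is known in the Cohen--Macaulay case \cite{EG},
for curves \cite{GLP}, and for smooth complex surfaces \cite{Laz}. For a
smooth complex variety $X$, Mumford proved that
$\reg I\leq(\dim X+1)(\deg X-2)+2$; see \cite{BM}, and \cite{BEL,KP} for
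improvements. In the other direction one has:

\begin{theorem}[{\cite{MP}}]\label{thm_MP}
Over any field, the regularity of nondegenerate homogeneous prime ideals
is not bounded by any polynomial in the degree.
\end{theorem}

These examples are Rees-like algebras of the ideals of Mayr and Meyer
\cite{MM}, whose first syzygies have doubly exponential degree \cite{BS}.
Such algebras are not normal; their singularities are studied in
\cite{MMM}. Further counterexamples appear in \cite{CCMPV}, and
\cite{MPsurvey} is a survey. McCullough \cite{McC} bounded the regularity
in terms of the first half of the resolution. Ullery \cite{Ullery}
constructed nonreduced ideals whose regularity is revealed at an
arbitrarily late step; for a fixed number of variables it is polynomial
in the degree of the generators, with an exponent smaller than that
number.

\medskip
Let $P$ be a polynomial ring over $K$ whose variables have positive
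degrees, and let $M$ be a finitely generated graded $P$-module. We write
$t_i^P(M)$, or $t_i(M)$, for the largest degree in which
$\Tor_i^P(M,K)$ is nonzero, and we set $t_i(M):=-\infty$ if this space
vanishes. The long exact sequence of $\Tor$ gives:

\begin{lemma}\label{lem_exact}
If $0\to Z\to C_q\to\cdots\to C_0\to M\to0$ is an exact sequence of
finitely generated graded $P$-modules, then
\begin{enumerate}
\item\label{item_exact_low}
$t_i(M)\leq\max_{0\leq j\leq i}t_{i-j}(C_j)$ for $0\leq i\leq q$;
\item\label{item_exact_high}
$t_0(Z)\leq\max\{t_{q+1}(M),\ t_q(C_0),\ t_{q-1}(C_1),\ldots,t_0(C_q)\}$.
\end{enumerate}
\end{lemma}

For a graded module $M$, let $M^{(c)}:=\bigoplus_kM_{kc}$, with $M_{kc}$
placed in degree $k$. We use the following vanishing theorem. It goes
back to Green \cite{Green}; the form below, valid in every
characteristic, is due to Bruns, Conca and R\"omer.

\begin{theorem}[{\cite{BCR}}]\label{thm_BCR}
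Let $Q$ be a standard graded polynomial ring and $c\geq1$. The $i$th
homology of the Koszul complex over $Q$ on a basis of $Q_c$ vanishes in
all degrees $\geq ic+i+c$. Equivalently, for every integer $d$,
$$
\Tor_i^{\Sym(Q_c)}\bigl(Q(-d)^{(c)},K\bigr)_k=0
\qquad\text{whenever}\quad(k-i-1)\,c\geq i+d .
$$
\end{theorem}

What matters for us is that the bound does not involve the number of
variables of $Q$.

\section{A family of graphs that are connected or acyclic}
\label{section_graphs}

Fix $L\geq2$, and set
$$
D_1:=1,\qquad D_{\ell+1}:=D_\ell(D_\ell+1),
$$
so that $D_L\geq2^{2^{L-2}}$. We define a finite graph $\Gamma_\mu$ for
each $\mu=(\eps_1,\gamma_1,\ldots,\eps_L,\gamma_L)\in\N^{2L}$ with all
$\eps_\ell\leq1$. It is the graph of configurations of a reversible
machine with nested counters. As in \cite{MM}, level $\ell+1$ counts to
$D_{\ell+1}$ by calling level $\ell$. The additional feature is a family
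of tests, which connect everything to a base point as soon as one of the
capacities $\gamma_\ell$ is too large.

\smallskip
The {\it states} are $\sts_1,\stt_1$ at level $1$, then
$\sts_\ell,\stt_\ell,\su_\ell,\sv_\ell,\sw_\ell$ at level $\ell$ for
$2\leq\ell\leq L$, and a single state $\so$ at level $L+1$. Put
$k(\su_\ell):=2$, $k(\sv_\ell)=k(\sw_\ell):=1$, and $k(\sigma):=0$ for
every other state $\sigma$. The {\it addresses} of level $\ell$, for
$1\leq\ell\leq L$, are listed below. Each has a length $k(\alpha)$, a
source and a target; $\ast$ is a new symbol.
$$
\begin{array}{|c|c|c|c|}\hline
\alpha&k(\alpha)&\text{source}&\text{target}\\\hline
{\rm in}&1&\sv_{\ell+1}&\sts_{\ell+1}\\
{\rm open}&2&\su_{\ell+1}&\sv_{\ell+1}\\
{\rm close}&2&\sw_{\ell+1}&\su_{\ell+1}\\
{\rm out}&1&\stt_{\ell+1}&\sw_{\ell+1}\\
\test(\sigma)&3&\sigma&\ast\\\hline
\end{array}
$$
The first four addresses occur only for $\ell<L$. The address
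$\test(\sigma)$ occurs for each state $\sigma$ of level $\ell+1$, and for
each state $\sigma$ of higher level with $k(\sigma)=0$.

A {\it frame} of level $\ell$ is a tuple
$$
(\alpha;a_1,\ldots,a_{k(\alpha)})\ \text{ if }\eps_\ell=1,
\qquad\qquad(\emptyset;a_1,a_2,a_3)\ \text{ if }\eps_\ell=0,
$$
where $\alpha$ is an address of level $\ell$ and
$0\leq a_i\leq\gamma_\ell$. If a frame $f$ has an address, $f+d$ denotes
the frame obtained by adding $d$ to its last entry. It is undefined if
the sum exceeds $\gamma_\ell$, and also if $\eps_\ell=0$.

\begin{definition}\label{def_graph}{\rm
The vertices of $\Gamma_\mu$ are $\ast$ and the tuples
$$
(\sigma;\ a_1,\ldots,a_{k(\sigma)};\ f_\ell,\ldots,f_L),
$$
where $\sigma$ is a state of level $\ell$, each $f_j$ is a frame of level
$j$, and $0\leq a_i\leq\gamma_{\ell-1}$. If $k(\sigma)>0$ we require
$\eps_{\ell-1}=1$. Such a vertex has {\it level} $\ell$. There is a
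single vertex with state $\so$, also denoted $\so$. The edges are the
following, whenever their ends are defined.
\begin{itemize}
\item {\it Calls.} Let $f_\ell=(\alpha;a_1,\ldots,a_{k(\alpha)})$. The
vertex $(\sts_\ell;f_\ell,\ldots,f_L)$ is joined to
$(\sigma;a_1,\ldots,a_{k(\sigma)};f_j,\ldots,f_L)$, where $\sigma$ is the
source of $\alpha$ and $j$ is its level. The vertex
$(\stt_\ell;f_\ell,\ldots,f_L)$ is joined in the same way to a vertex
whose state is the target of $\alpha$, unless $\alpha$ is a test. In that
case it is joined to $\ast$ if $a_3<\gamma_\ell$, and it has no call edge
if $a_3=\gamma_\ell$.
\item {\it Shifts} join $(\sw_\ell;a;f_\ell,\ldots,f_L)$ to
$(\sv_\ell;a+1;f_\ell,\ldots,f_L)$.
\item {\it Steps} join $(\su_\ell;a,b;f_\ell,f_{\ell+1},\ldots)$ to
$(\su_\ell;a,b+1;f_\ell+1,f_{\ell+1},\ldots)$.
\item {\it Jumps} join $(\sts_1;f_1,f_2,\ldots)$ to
$(\stt_1;f_1+1,f_2,\ldots)$.
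\end{itemize}
}\end{definition}

Set $\mu^\circ:=(1,D_1,\ldots,1,D_{L-1},1,D_L+1)$.

\begin{proposition}\label{prop_graph}
Each $\Gamma_\mu$ is connected or is a forest. The graph
$\Gamma_{\mu^\circ}$ contains a cycle, while $\Gamma_\mu$ is a forest for
all $\mu\neq\mu^\circ$ with $\mu\leq\mu^\circ$ componentwise.
\end{proposition}

The proof removes the levels one at a time. Fix $\mu$. For
$1\leq h\leq L$, let $G^h$ be the graph whose vertices are $\ast$, the
vertices of level $>h$, and those with state $\sts_h$ or $\stt_h$, and
whose edges are the calls, shifts and steps between them. Let $\Gamma^h$
be obtained from $G^h$ by joining $(\sts_h;f_h,f_{h+1},\ldots)$ to
$(\stt_h;f_h+D_h,f_{h+1},\ldots)$ whenever $f_h+D_h$ is defined. We call
these edges {\it jumps} too. Thus $\Gamma^1=\Gamma_\mu$. Finally, let
$G^{L+1}=\Gamma^{L+1}$ consist of the isolated vertices $\so$ and $\ast$.

\begin{lemma}\label{lem_levels}
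Let $1\leq h\leq L$.
\begin{enumerate}
\item\label{item_small}
If $\eps_h=0$ or $\gamma_h<D_h$, then $\Gamma^h$ is a forest.
\item\label{item_large}
If $\eps_h=1$ and $\gamma_h>D_h$, then $\Gamma^h$ is connected.
\item\label{item_equal}
If $\eps_h=1$ and $\gamma_h=D_h$, then $\Gamma^h$ is homotopy equivalent
to the disjoint union of $\Gamma^{h+1}$ and a finite set of points. This
set is empty if $h=L$, or if $\eps_{h+1}=1$ and
$\gamma_{h+1}\geq D_{h+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{item_small}): There are no jumps, so $\Gamma^h=G^h$. We show by
descending induction on $h$ that $G^h$ is a forest for every $\mu$. Its
vertices of level $h$ have degree at most one. After deleting them, we
are left with the disjoint union of $G^{h+1}$ and the graph formed by the
shifts and steps of level $h+1$. The latter is a disjoint union of paths.

\smallskip
(\ref{item_large}): Consider a vertex whose state $\sigma$ is such that
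$\test(\sigma)$ is an address of level $h$. It is joined by a call to a
vertex $(\sts_h;f_h,\ldots)$ in which $f_h$ has address $\test(\sigma)$
and last entry $0$; any intermediate frames can be chosen arbitrarily. A
jump and a second call lead from there to $\ast$, because
$D_h<\gamma_h$.

Any other vertex of level $j>h$ has $j>h+1$ and a state $\sigma$ with
$k(\sigma)>0$. Then $\eps_{j-1}=1$, and the address $\test(\sigma)$ of
level $j-1$ joins it to a vertex with state $\sts_{j-1}$, which has just
been treated. Finally, a vertex of level $h$ has a call edge to a higher
level or to $\ast$, unless it has state $\stt_h$, a test as address, and
last entry $\gamma_h$. In this last case a jump joins it to a vertex with
state $\sts_h$.

\smallskip
(\ref{item_equal}): Put $D:=D_h$. Every jump changes the last entry of
$f_h$ from $0$ to $D$. A vertex of level $h$ that is not on a jump is a
leaf, and we delete it. If a jump has a test as address, its end with
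state $\stt_h$ has no call edge, so we can delete its two ends one after
the other. These deletions preserve the homotopy type, and they finish
the proof if $h=L$.

Suppose $h<L$. The remaining vertices of level $h$ are the interior
vertices of paths of the form call--jump--call, and we replace each such
path by one edge. We now omit the subscript $h+1$ from the states and
write $\su(a,b)$, $\sv(a)$, $\sw(a)$. For each tuple of frames
$(f_{h+1},\ldots,f_L)$, the addresses in, open, close and out have
produced exactly the edges
$$
\{\sts,\sv(0)\},\quad\{\sv(a),\su(a,0)\},\quad\{\su(a,D),\sw(a)\},\quad
\{\sw(D),\stt\}\qquad(0\leq a\leq D).
$$
Let $H$ be the graph on the vertices of level $h+1$ formed by these
edges and by the shifts and steps. Forgetting the frames maps $H$ to the
path
$$
\Pi:\quad\sts,\ \sv(0),\ \su(0,0),\ldots,\su(0,D),\ \sw(0),\ \sv(1),\
\ldots,\ \su(D,D),\ \sw(D),\ \stt ,
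$$
which has $D(D+1)=D_{h+1}$ steps. Given a lift of one end of an edge of
$\Pi$, the edge has at most one lift through it, and only a step can fail
to lift. Hence each component of $H$ maps isomorphically onto a subpath
of $\Pi$.

The components mapping onto $\Pi$ are subdivisions of the jumps of
$\Gamma^{h+1}$, one for each jump. A component containing exactly one end
of $\Pi$ is a path attached to $G^{h+1}$ at one vertex. A component
containing neither end is a contractible component of the whole graph.
This gives the homotopy equivalence.

If $\eps_{h+1}=1$, a component of the last kind is blocked by a step on
each side. Along it, the last entry of $f_{h+1}$ therefore runs from $0$
to $\gamma_{h+1}$. Counting steps gives $\gamma_{h+1}+2\leq D_{h+1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_graph}]
If $(\eps_h,\gamma_h)=(1,D_h)$ for all $h$, then $\Gamma_\mu$ is a forest
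by Lemma~\ref{lem_levels}~(\ref{item_equal}). Otherwise, let $h$ be the
first index where this fails. If $\eps_h=0$ or $\gamma_h<D_h$, then
$\Gamma_\mu$ is a forest by (\ref{item_small}) and (\ref{item_equal}).
These two cases include every $\mu\leq\mu^\circ$ other than $\mu^\circ$.
In the remaining case, (\ref{item_equal}) shows that $\Gamma_\mu$ is
homotopy equivalent to $\Gamma^h$, which is connected by
(\ref{item_large}). For $\mu=\mu^\circ$ we have $h=L$, and the frames
$(\test(\so);0,0,0)$ and $(\test(\so);1,0,0)$ give two different paths
from $\so$ to $\ast$ in $\Gamma^L$.
\end{proof}

\section{Syzygies of large degree at a prescribed step}
\label{section_modules}

The dichotomy in Proposition~\ref{prop_graph} is what allows us to move
the syzygies of large degree along the resolution.

\begin{proposition}\label{prop_module}
For each $q\geq2$ there is an integer $\rho$ with the following property.
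For all large $L$ there are a standard graded polynomial ring $T$ and a
finitely generated $\N$-graded $T$-module $M$ such that\,{\rm:}
\begin{enumerate}
\item\label{item_mod_size}
$L\leq\dim T\leq L^\rho$, and $\dim_K\Tor^T_i(M,K)\leq L^\rho$ for
$i\leq q$;
\item\label{item_mod_low}
$t_i(M)\leq\rho$ for $i\leq q$;
\item\label{item_mod_high}
$t_{q+1}(M)\geq2^{2^{L-2}}$.
\end{enumerate}
\end{proposition}

We first assemble the chain complexes of the graphs $\Gamma_\mu$ into a
map of modules. For vector spaces $U,U'$ graded by the same monoid, let
$U\circ U':=\bigoplus_\mu U_\mu\otimes_KU'_\mu$ be their Segre product,
and let $U^{\circ q}$ be the $q$th Segre power.

Let $A:=K[x,y]$ and $\bar A:=A/(x-y)$. We identify the monomial
$x^ay^{\gamma-a}$ of $A_\gamma$ with the integer $a$. For $0\leq k\leq3$,
let $B^k$ be the Segre product of $k$ copies of $A$ followed by $3-k$
copies of $\bar A$. It is a quotient of the ring $B^3$, and its basis in
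degree $\gamma$ is $\{0,\ldots,\gamma\}^k$. For $k\geq1$, let
$\widetilde B^k$ be obtained from $B^k$ by replacing the $k$th factor by
$A(-1)$. Multiplication by $y$ and by $x$ in that factor gives two
$B^3$-linear maps $\widetilde B^k\to B^k$. On the last entry of a basis
element they act as $a\mapsto a$ and $a\mapsto a+1$, for
$0\leq a<\gamma$.

Take a variable $r_\alpha$ for each address $\alpha$ of level $\ell$, and
set
$$
\Lambda_\ell:=B^3\otimes_KK[r_\alpha]_\alpha/(r_\alpha r_{\alpha'})_{\alpha,\alpha'} .
$$
This ring is bigraded by $(\eps,\gamma)$, where $\eps$ is the degree in
the $r_\alpha$ and $\gamma$ is the degree in $B^3$. It has the quotients
$$
\Phi_\ell:=B^3\oplus\bigoplus_\alpha r_\alpha B^{k(\alpha)},\qquad
\Psi^k_\ell:=B^k\oplus rB^k ,
$$
where every $r_\alpha$ acts on $\Psi_\ell^k$ as $r$, and $r^2=0$. In
bidegree $(\eps_\ell,\gamma_\ell)$ with $\eps_\ell\leq1$, the frames of
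level $\ell$ form a basis of $\Phi_\ell$, while $\Psi^0_\ell$ has
dimension one.

Let $\Lambda:=\Lambda_1\otimes_K\cdots\otimes_K\Lambda_L$, an
$\N^{2L}$-graded ring. For $1\leq\ell\leq L+1$, consider the
$\Lambda$-module
$$
Y_\ell:=\Psi^0_1\otimes\cdots\otimes\Psi^0_{\ell-1}\otimes
\Phi_\ell\otimes\cdots\otimes\Phi_L .
$$
Each type of vertex or edge of level $\ell$ is assigned the module
obtained from $Y_\ell$ by replacing at most two factors, as in the
following table. In the last four rows there is one module for each
admissible address $\alpha$ of level $\ell$, and in the rows for calls
there is one for each admissible state $\sts_\ell$, $\stt_\ell$.
$$
\begin{array}{|l|c|c|}\hline
&\text{factor }\ell-1&\text{factor }\ell\\\hline
\text{vertices with state $\sigma$, $k(\sigma)=0$}&&\\
\text{vertices with state $\sigma$, $k(\sigma)>0$}&rB^{k(\sigma)}&\\\hline
\text{shifts}&r\widetilde B^1&\\
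\text{steps}&r\widetilde B^2&r_\alpha\widetilde B^{k(\alpha)}\\
\text{jumps ($\ell=1$)}&&r_\alpha\widetilde B^{k(\alpha)}\\
\text{calls not ending at $\ast$}&&r_\alpha B^{k(\alpha)}\\
\text{calls ending at $\ast$}&&r_\alpha\widetilde B^3\\\hline
\end{array}
$$
Let $C^{\rm v}$ and $C^{\rm e}$ be the direct sums of the vertex modules
and of the edge modules. They vanish in degree $\mu$ if some
$\eps_\ell\geq2$. Otherwise, their bases in degree $\mu$ are the vertices
other than $\ast$ and the edges of $\Gamma_\mu$.

For each type of edge, the map sending an edge to one of its two ends,
with $\ast$ read as $0$, is $\Lambda$-linear. Indeed, it is a tensor
product of composites of inclusions, the maps $\widetilde B^k\to B^k$,
and the natural surjections $\Phi_j\to\Psi_j^0$ and
$r_\alpha B^k\to rB^{k'}$ with $k'\leq k$. Taking differences, we obtain
a homomorphism
$$
\partial:C^{\rm e}\longrightarrow C^{\rm v}
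$$
whose component of degree $\mu$ is zero or is the relative chain complex
of $(\Gamma_\mu,\ast)$. By Proposition~\ref{prop_graph}, {\it each
$\partial_\mu$ is injective or surjective}.

\begin{proof}[Proof of Proposition~\ref{prop_module}]
Let $C_\bullet$ be the $q$th Segre power of the two-term complex
$\partial$. Its component of degree $\mu$ is the $q$th tensor power of
the complex $\partial_\mu$. Since $\partial_\mu$ has homology in at most
one position, the K\"unneth formula gives an exact sequence of
$\Lambda^{\circ q}$-modules
\begin{equation}\label{eq_segre}
0\to Z\to C_q\to\cdots\to C_0\to M\to0,
\end{equation}
where $Z:=(\ker\partial)^{\circ q}$ and
$M:=({\rm coker}\,\partial)^{\circ q}$.

For the total degree, $\Lambda_\ell^{\circ q}$ is generated by its
elements of degree one. Let $T_\ell$ be the symmetric algebra on these
elements, and let $T:=T_1\otimes\cdots\otimes T_L$. There are at most
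$2L+8$ addresses of each level, so
$L\leq\dim T\leq L(8^q+(2L+8)^q)$. We regard (\ref{eq_segre}) as a
sequence of graded $T$-modules.

Each $C_j$ is a finite direct sum of modules
$W_1\otimes\cdots\otimes W_L$, where $W_\ell$ is a Segre product of $q$
of the $\Lambda_\ell$-modules used above. For all but at most $2q$ values
of $\ell$, all of these $q$ modules are quotients of $\Lambda_\ell$, so
that $W_\ell$ is a quotient of $T_\ell$. We claim that every $W_\ell$
satisfies
\begin{equation}\label{eq_W}
\reg W_\ell\leq3q+1 .
\end{equation}
Indeed, $W_\ell$ is an extension of its part with $\eps=0$ by its part
with $\eps=1$. Up to a shift by $\eps$, each part is a direct sum of
Segre products of $3q$ modules taken from $A$, $A(-1)$ and $\bar A$. Such
a product has the form
$$
\bigoplus_{\gamma\geq0}
H^0\bigl((\PP^1)^h,\OO(\gamma-e_1,\ldots,\gamma-e_h)\bigr),
\qquad h\leq3q,\quad e_i\in\{0,1\}.
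$$
These line bundles have no higher cohomology for $\gamma\geq0$. So the
module, which has dimension $h+1$, has no local cohomology in nonnegative
degrees. Its regularity is thus at most $h$, and (\ref{eq_W}) follows.

The space $\Tor_i^T(W_1\otimes\cdots\otimes W_L,K)$ is the direct sum of
the spaces $\bigotimes_\ell\Tor^{T_\ell}_{i_\ell}(W_\ell,K)$ with
$\sum i_\ell=i$. In each of them, all but at most $i+2q$ factors are
concentrated in degree zero. By (\ref{eq_W}),
\begin{equation}\label{eq_C}
t_i(C_j)\leq i+(3q+1)(i+2q).
\end{equation}
This bound is independent of $L$, and (\ref{item_mod_low}) follows from
Lemma~\ref{lem_exact}~(\ref{item_exact_low}).

The module $C_0$ is a direct sum of at most $(5L)^q$ submodules of
quotients of $T$. Hence $\dim_KM_d$ is bounded by a polynomial in $L$ for
each fixed $d$. Computing $\Tor$ with the Koszul complex and using
(\ref{item_mod_low}), we get (\ref{item_mod_size}) after increasing
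$\rho$.

Finally, Proposition~\ref{prop_graph} shows that $Z_{\mu^\circ}\neq0$ and
that $Z_\mu=0$ for all other $\mu\leq\mu^\circ$. So $Z$ has a minimal
generator of multidegree $\mu^\circ$, and $t_0(Z)\geq D_L$. For large
$L$, assertion (\ref{item_mod_high}) follows from (\ref{eq_C}) and
Lemma~\ref{lem_exact}~(\ref{item_exact_high}).
\end{proof}

\section{A normal domain associated to a complex}\label{section_normal}

We now construct a normal domain which, as a module over a polynomial
subring $T$, is the direct sum of a given syzygy module and a free
module.

\begin{proposition}\label{prop_normal}
Let $T$ be a standard graded polynomial ring and $m,b\geq1$. Let
$$
F^\bullet:\quad F^0\to F^1\to\cdots\to F^m
$$
be a complex of nonzero finitely generated graded free $T$-modules,
generated in degrees between $1$ and $b$, which is exact at $F^i$ for
$0<i<m$. Set $E:=\ker(F^0\to F^1)$ and $\nu:=\dim T+\sum_i\rank F^i$.
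Then there is a finitely generated graded $T$-algebra $S$ with $S_0=K$
and with a second grading $S=\bigoplus_{j\geq0}S_{[j]}$, called weight,
such that\,{\rm:}
\begin{enumerate}
\item\label{item_S_summand}
$S_{[0]}=T$, and $E$ is a direct summand of the graded $T$-module
$S_{[1]}$.
\item\label{item_S_size}
$\dim_KS_d\leq\lambda\,(\nu+1)^d$, where $\lambda$ depends only on $K$,
$m$ and $d$.
\item\label{item_S_normal}
$S$ is a normal domain satisfying $(S_{m+1})$. The ideal
$S_+:=\bigoplus_{j>0}S_{[j]}$ has height $>m$, and
$\Spec S\setminus V(S_+)$ is smooth over $\Spec T$. All this remains true
after any extension of $K$.
\item\label{item_S_tor}
$S$ is finite over a polynomial ring $P$ whose variables have degrees
between $1$ and $b$, and for all $i$,
$$
t_i^P(S)\leq\max\Bigl\{b(i+m+2),\
\max_{0\leq j\leq i}\bigl(t_j^T(E)+(i-j)b\bigr)\Bigr\}.
$$
\end{enumerate}
\end{proposition}

The starting point is the fact, due to Eisenbud and Schreyer \cite{ES},
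that a bounded free complex is the direct image of a vector bundle on a
projective space. We recall a construction, since we need the filtration
that comes with it. Write $\PP^m_T:=\PP^m\times\Spec T$ and
$\Omega^i:=\Omega^i_{\PP^m}$. All sheaves on $\PP^m_T$ below carry the
grading coming from $T$, the coordinates of $\PP^m$ having degree zero.

\begin{lemma}\label{lem_bundle}
There is a graded vector bundle $\UU$ on $\PP^m_T$ which has a filtration
with quotients $F^i\otimes_K\Omega^i$, $0\leq i\leq m$, and satisfies
$H^i(\PP^m_T,\UU)\cong H^i(F^\bullet)$ for all $i$.
\end{lemma}

\begin{proof}
Let $\mathcal K_j:=\bigwedge^jK^{m+1}\otimes\OO(-j)$ be the terms of the
exact Koszul complex on $\PP^m$. The kernel of
$\mathcal K_j\to\mathcal K_{j-1}$ is $\Omega^j$. The total complex
$\mathcal G^k:=\bigoplus_{i-j=k}F^i\otimes_K\mathcal K_j$ is a bounded
exact complex of vector bundles. So
$\UU:=\ker(\mathcal G^0\to\mathcal G^1)$ is a vector bundle, with
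resolution $\mathcal G^0\to\cdots\to\mathcal G^m$. Only the
$\mathcal K_j$ with $j\leq m$ occur in this resolution. Hence its terms
have no higher cohomology, and its complex of global sections is
$F^\bullet$. The subcomplexes $F^{\geq i}$ induce a filtration of
$\mathcal G^\bullet$ with exact quotients
$F^i\otimes\mathcal K_\bullet$. Taking cycles in position zero gives the
filtration of $\UU$.
\end{proof}

The symmetric powers of $\UU$ have cohomology that we cannot control. We
remove it by twisting, and we recover the cohomology of $\UU$ itself by
passing to a finite cover of $\PP^m$.

The bundles $\Omega^i(m+2)$ are ample, so their large symmetric powers
are $0$-regular by Serre vanishing. Hence there is an integer
$\kappa\geq m+2$, depending only on $m$ and $K$, such that
$\Sym^j\Omega^i$ is $\kappa j$-regular for all $i$ and $j$. Fix
$N\geq2\kappa$ with $N+1$ invertible in $K$. Let $V\subset\PP^{m+1}$ be
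the Fermat hypersurface of degree $N+1$, and let $\pi:V\to\PP^m$ be a
coordinate projection. Then $V$ is smooth and geometrically connected,
and $\pi_*\OO_V=\bigoplus_{a=0}^N\OO(-a)$. On $V_T:=V\times\Spec T$ set
$$
\EE:=\pi^*(\UU(N)),\qquad S_{[j]}:=H^0(V_T,\Sym^j\EE).
$$
The rank $e$ of $\EE$ is at least $2^m\geq m+1$. The projection formula
gives
\begin{equation}\label{eq_projection}
H^i(V_T,\Sym^j\EE)=\bigoplus_{a=0}^N
H^i\bigl(\PP^m_T,(\Sym^j\UU)(jN-a)\bigr).
\end{equation}

\begin{lemma}\label{lem_cohomology}
With this notation\,{\rm:}
\begin{enumerate}
\item\label{item_coh_one}
$S_{[0]}=T$, and $S_{[1]}$ is the direct sum of $E$ and a free module
generated in degrees between $1$ and $b$.
\item\label{item_coh_two}
For $j\geq2$, the module $S_{[j]}$ is free, generated in degrees between
$j$ and $bj$. The bundle $\Sym^j\EE$ has no higher cohomology, and
neither does its restriction $\Sym^j\EE_0$ to the fibre over the origin
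of $\Spec T$. Moreover, $S_{[j]}\otimes_TK=H^0(V,\Sym^j\EE_0)$.
\item\label{item_coh_middle}
$H^i(V_T,\Sym^j\EE)=0$ for $0<i<m$ and all $j\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j=0$ the assertions follow from (\ref{eq_projection}). For $j=1$,
the summands in (\ref{eq_projection}) come from
$\UU,\UU(1),\ldots,\UU(N)$. The first contributes $H^i(F^\bullet)$, which
is $E$ for $i=0$ and vanishes for $0<i<m$. For $k>0$, the bundles
$\Omega^i(k)$ have no higher cohomology, by Bott's formula. So neither
does $\UU(k)$, and its module of sections is an iterated extension of the
free modules $F^i\otimes H^0(\Omega^i(k))$.

Let $j\geq2$, and choose homogeneous bases of the $F^i$. The bundle
$\Sym^j\UU$ has a filtration whose quotients are indexed by the monomials
of length $j$ in the basis elements. Each quotient has the form
\begin{equation}\label{eq_pieces}
T(-d)\otimes_K\bigotimes_s\Sym^{j_s}\Omega^{i_s},
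\qquad\sum_sj_s=j,\quad j\leq d\leq bj .
\end{equation}
Regularity is subadditive on tensor products of vector bundles
\cite[Proposition~1.8.9]{PAG}. After twisting by $jN-a$, with $a\leq N$,
the bundle on $\PP^m$ in (\ref{eq_pieces}) therefore has regularity at
most $\kappa j-(j-1)N\leq\kappa(2-j)\leq0$. So it has no higher
cohomology. All the assertions for $j\geq2$ follow by induction along the
filtration.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_normal}]
Let $S:=\bigoplus_{j\geq0}S_{[j]}$. Assertion (\ref{item_S_summand}) and
the equality $S_0=K$ are contained in Lemma~\ref{lem_cohomology}.

\smallskip
(\ref{item_S_size}): Use (\ref{eq_projection}) and the filtrations
(\ref{eq_pieces}), which exist for every $j$. They bound $\dim_KS_d$ by a
sum with one term for each monomial of degree $d$ in the variables of $T$
and the basis elements of the $F^i$. There are at most $(\nu+1)^d$ such
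monomials. Each term is the dimension of the space of sections of a
bundle on $\PP^m$ taken from a finite list, which depends only on $m$,
$N$ and $d$.

\smallskip
(\ref{item_S_normal}): The bundles $\Omega^i(N-1)$ are globally generated
and have no $H^1$, so $\UU(N-1)$ is globally generated. Hence the
tautological bundle $\OO(1)$ on the projective bundle $X:=\PP(\EE)$ of
rank one quotients is very ample over $\Spec T$. The scheme $X$ is smooth
and projective over $\Spec T$, with geometrically connected fibres of
dimension $m+e-1$, and $S$ is the section ring of $\OO_X(1)$. It follows
that $S$ is a finitely generated normal domain, that $S_+$ has height
$m+e$, and that $\Spec S\setminus V(S_+)$ is a $\mathbb G_m$-torsor over
$X$.

For $j<0$ we have $H^i(X,\OO(j))=0$ whenever $i<e-1$, and $e-1\geq m$.
Together with Lemma~\ref{lem_cohomology}~(\ref{item_coh_middle}), this
gives
$$
H^0_{S_+}(S)=H^1_{S_+}(S)=0,\qquad
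H^{i+1}_{S_+}(S)=\bigoplus_{j\in\mathbb Z}H^i(X,\OO(j))=0\quad(0<i<m).
$$
So $S$ has depth at least $m+1$ at every prime containing $S_+$. It is
regular at all other primes, and hence satisfies $(S_{m+1})$. The
construction commutes with extensions of $K$.

\smallskip
(\ref{item_S_tor}): Let $G:=H^0(\PP^m_T,\UU(N))\subset S_{[1]}$. It is a
free $T$-module, generated in degrees between $1$ and $b$, and it
generates $\EE$. Put $P:=\Sym_T(G)$. As a $P$-module, $S$ has a
filtration with quotients $S_{[0]}$, $S_{[1]}$ and
$S':=\bigoplus_{j\geq2}S_{[j]}$. The first two are killed by $G$. Their
minimal resolutions over $P$ are obtained from those over $T$ by
tensoring with the Koszul complex on a basis of $G$, so they satisfy the
required bound.

The module $S'$ is free over $T$. Thus
$\Tor^P_i(S',K)=\Tor_i^{\bar P}(\bar S',K)$, where
$$
\bar P:=P\otimes_TK,\qquad
\bar S':=S'\otimes_TK=\bigoplus_{j\geq2}H^0(X_0,\OO(j)),\qquad
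X_0:=\PP(\EE_0).
$$
The ring $\bar P$ is standard graded by weight. The morphism
$X_0\to{\rm Proj}\,\bar P$ is finite because $\OO_{X_0}(1)$ is ample, so
$\bar S'$ is a finite $\bar P$-module. By Nakayama's lemma, $S'$ is
finite over $P$.

We claim that $H^i(X_0,\OO(m+2-i))=0$ for all $i>0$. For $i\leq m$ this
is Lemma~\ref{lem_cohomology}~(\ref{item_coh_two}). For
$m<i\leq\dim X_0=m+e-1$, the twist $j=m+2-i$ is greater than $-e$. So the
group is zero if $j<0$, and is $H^i(V,\Sym^j\EE_0)=0$ if $j\geq0$. This
proves the claim. Therefore $\bar S'$ has regularity at most $m+2$ with
respect to weight, and $\Tor_i^{\bar P}(\bar S',K)$ lies in weights at
most $i+m+2$. In the Koszul complex computing this space, an element of
weight $j$ has degree at most $bj$. Hence $t_i^P(S')\leq b(i+m+2)$.
\end{proof}

\section{The shape of the Betti diagram}\label{section_shape}

It remains to pass from $S$ to a standard graded ring. The next lemma
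follows the method of \cite{BCR}. Its point is that $c$ depends neither
on the number of variables nor on the later steps of the resolution.

\begin{lemma}\label{lem_veronese}
Given positive integers $p$, $b$ and $\theta$, there is an integer $c$
with the following property. Let $P$ be a polynomial ring whose variables
have degrees between $1$ and $b$. Let $S$ be a finite $\N$-graded
$P$-algebra with $S_0=K$ and $t_i^P(S)\leq\theta$ for $i\leq p$. Then
$\Sym(S_c)\to S^{(c)}$ is surjective, and its kernel has property $N_p$.
\end{lemma}

\begin{proof}
Put $c_1:=b!$. Write $P=P^1\otimes\cdots\otimes P^b$, where $P^w$ is
generated by the variables of degree $w$. Let $Q^w$ be the symmetric
algebra on the elements of degree $c_1$ of $P^w$, and let
$Q:=Q^1\otimes\cdots\otimes Q^b$. Theorem~\ref{thm_BCR} gives
$t_i^{Q^w}(P^w)\leq(2i+1)c_1$, and so $t_i^Q(P)\leq(2i+b)c_1$. By
Lemma~\ref{lem_exact}~(\ref{item_exact_low}), applied to the resolution
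of $S$ over $P$, we get $t_i^Q(S)\leq\theta+(2p+b)c_1$ for $i\leq p$. Now
pass to the direct summand $S^{(c_1)}$ and divide all degrees by $c_1$.
Then $Q$ is standard graded, and
$$
t_i^Q(S^{(c_1)})\leq\theta':=\theta+2p+b\qquad(i\leq p).
$$

Let $c_2:=\theta'+p$ and $c:=c_1c_2$. For $0\leq d\leq\theta'$ and
$i\leq p$, Theorem~\ref{thm_BCR} shows that $t_i(Q(-d)^{(c_2)})\leq i+1$
over $\Sym(Q_{c_2})$. Apply the exact functor $(-)^{(c_2)}$ to the
resolution of $S^{(c_1)}$ over $Q$, and use Lemma~\ref{lem_exact} again.
For $W=Q_{c_2}$ we obtain
\begin{equation}\label{eq_linear}
\Tor_i^{\Sym(W)}(S^{(c)},K)_j=0\qquad(i\leq p,\ j>i+1).
\end{equation}

By the long exact sequence of Koszul homology, (\ref{eq_linear}) persists
when a variable of degree one is adjoined to $W$. So it holds for
$W=Q_{c_2}\oplus S_c$. After a linear change of variables, the first
summand acts as zero, and the Koszul homology on $S_c$ is a direct
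summand of that on $W$. Hence (\ref{eq_linear}) holds for $W=S_c$. The
case $i=0$ gives the surjectivity. The kernel contains no linear form, so
the cases $1\leq i\leq p$ give property $N_p$.
\end{proof}

The ideals that we obtain have a Betti diagram of the following shape:
$$
\begin{array}{|c|ccccc|}\hline
&0&\cdots&p-1&p&\cdots\\\hline
2&\bullet&\cdots&\bullet&\ast&\cdots\\
3&-&\cdots&-&\ast&\cdots\\
\vdots&\vdots&&\vdots&\vdots&\\
j-p&-&\cdots&-&\bullet&\cdots\\
\vdots&\vdots&&\vdots&\vdots&\\\hline
\end{array}
$$
Here $\bullet$ marks a nonzero entry, $-$ a zero entry, and $\ast$ an
entry about which we make no claim.

\begin{remark}{\rm
The varieties of Theorem~\ref{thm_main} have large dimension. They are
singular and they are not arithmetically Cohen--Macaulay. The theorem
says nothing about (\ref{eq_EG}) for smooth varieties. Nor does it decide
the question of \cite{CKV} for Koszul or Cohen--Macaulay algebras, where
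the regularity is at most linear in $n$.
}\end{remark}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
A {\it constant} will mean a number depending only on $p$ and $K$. Let
$L$ be large, and take $T$, $M$ and $\rho$ from
Proposition~\ref{prop_module} with $q:=2p+1$. Adjoin one more variable
$z$ to $T$ and replace $M$ by $M\otimes_KK[z]$; this does not change the
Betti numbers. Let $F_\bullet$ be the minimal free resolution of $M(-1)$.
The modules $F_0,\ldots,F_q$ are nonzero and are generated in degrees
between $1$ and $b:=\rho+1$. Apply Proposition~\ref{prop_normal}, with
$m=p$, to the complex $F_p\to\cdots\to F_0$. For
$E=\ker(F_p\to F_{p-1})$ there is an exact sequence
\begin{equation}\label{eq_E}
0\to Z\to F_{2p+1}\to\cdots\to F_{p+1}\to E\to0,
\qquad\tau:=t_0(Z)\geq2^{2^{L-2}} .
\end{equation}

\smallskip
(\ref{item_linear}): By (\ref{eq_E}), $t_i^T(E)\leq b$ for $i\leq p$. So
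Proposition~\ref{prop_normal}~(\ref{item_S_tor}) bounds $t_i^P(S)$ by a
constant for $i\leq p$. Lemma~\ref{lem_veronese} provides a constant $c$
such that $S^{(c)}=R/I$, where $R:=\Sym(S_c)$ and $I$ has property $N_p$.
The number $n=\dim_KS_c$ of variables satisfies
\begin{equation}\label{eq_n}
L\leq n\leq L^{\eta}
\end{equation}
for a constant $\eta$, by
Propositions~\ref{prop_module}~(\ref{item_mod_size}) and
\ref{prop_normal}~(\ref{item_S_size}).

\smallskip
(\ref{item_normal}): A Veronese subring of a normal domain is a normal
domain. The extension $S^{(c)}\subset S$ is a finite extension of affine
domains, so it preserves heights of primes. Since $S^{(c)}$ is a direct
summand of $S$, it inherits $(S_{p+1})$.

If $x$ is a variable of $T$, then $S[x^{-1}]$ is free over
$S^{(c)}[x^{-c}]$, with basis $1,x,\ldots,x^{c-1}$. Regularity of local
rings descends along faithfully flat maps. Hence $S^{(c)}$ is regular
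outside the image of $V(S_+)\cup V(\mathfrak mS)$, where $\mathfrak m$ is
the irrelevant ideal of $T$. By
Proposition~\ref{prop_normal}~(\ref{item_S_normal}), $V(S_+)$ has
codimension $>p$, and $V(\mathfrak mS)\setminus V(S_+)$ has codimension
$\dim T>p$. This proves $(R_p)$. The same arguments apply after any
extension of $K$.

\smallskip
(\ref{item_jump}): The ring $R$ and the minimal resolution of $S^{(c)}$
over $R$ are also graded by weight. The part of $R$ of weight zero is
$R':=\Sym(T_c)$, and the part of weight one is a direct sum of copies of
$R'(-1)$. So the part of weight one of the resolution is a free
$R'$-resolution of $(S_{[1]})^{(c)}$. Since $E$ is a direct summand of
$S_{[1]}$, we get
\begin{equation}\label{eq_strand}
t_{p+1}^{R'}(E^{(c)})\leq t^R_{p+1}(R/I)+1 .
\end{equation}

The module $Z$ is extended from the polynomial ring without $z$, and it
has a minimal generator of degree $\tau$. The product of this generator
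with any power of $z$ lies outside the submodule generated by the
elements of degree $<\tau$. One of these products has degree divisible by
$c$, and therefore $t_0^{R'}(Z^{(c)})\geq\tau/c$. On the other hand,
Theorem~\ref{thm_BCR} bounds $t_i^{R'}(F_j^{(c)})$ by a constant for
$i\leq p$ and $j\leq2p+1$. Apply $(-)^{(c)}$ to (\ref{eq_E}). For large
$L$, Lemma~\ref{lem_exact}~(\ref{item_exact_high}) gives
$t_{p+1}^{R'}(E^{(c)})\geq\tau/c$.

Set $\delta:=1/(2\eta)$. By (\ref{eq_strand}) and (\ref{eq_n}), for large
$L$ we have
$$
t_p^R(I)=t^R_{p+1}(R/I)\geq\frac{2^{2^{L-2}}}{c}-1\geq2^{2^{\sqrt L}}
\geq2^{2^{n^\delta}} .
$$
Since $n\geq L$, infinitely many values of $n$ occur.
\end{proof}

\end{document}
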